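\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mt}{\widetilde M}
\newcommand{\mb}{\overline M}
\newcommand{\RR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bO}{\mathbf O}
\newcommand{\bx}{\mathbf x}
\newcommand{\fb}{\mathfrak b}
\newcommand{\mBM}{m_{\mathrm{BM}}}
\newcommand{\tBM}{\widetilde m_{\mathrm{BM}}}
\newcommand{\conj}{\operatorname{Conj}}
\newcommand{\id}{\operatorname{id}}

\title{Counting in a conjugacy class without curvature pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
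Let $M$ be a closed negatively curved manifold of any dimension. We count the orbit points of a nontrivial conjugacy class of $\pi_1(M)$ in a large ball of the universal cover. The error term is exponentially small, uniformly in the conjugacy class, and no pinching condition is needed. The same holds for convex cocompact manifolds whose limit set is not locally contained in a hypersurface. The proof includes a new proof of exponential mixing of the geodesic flow, which applies to these infinite volume manifolds as well.
\end{abstract}

\maketitle

\section{Introduction}

{\bf Statement of the main result.}
Let $\mt$ be a complete, simply connected $C^\infty$ Riemannian manifold of dimension $n\ge2$ with curvature in $[-\fb^2,-1]$, where $\fb\geq1$ is arbitrary. Let $\Gamma$ be a torsion-free, non-elementary, convex cocompact group of isometries, with limit set $\Lambda$ and critical exponent $\delta$, and put $M=\Gamma\backslash\mt$. After rescaling, every closed negatively curved manifold is of this form, and $\delta$ is then the topological entropy of its geodesic flow.

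For $\eta\in\partial_\infty\mt$, the geodesics issuing from $\eta$ identify $\partial_\infty\mt\setminus\{\eta\}$ with a horosphere, and so give it a differentiable structure. We call $\Lambda$ \emph{thick} if, for every $\eta\in\Lambda$, no nonempty open subset of $\Lambda\setminus\{\eta\}$ lies in a $C^1$ hypersurface for this structure. This is automatic when $M$ is closed, since then $\Lambda=\partial_\infty\mt$. It also holds when $\delta>(n-2)\fb$, and hence for all convex cocompact surfaces (Lemma \ref{examples}).

For $\id\ne\gamma\in\Gamma$, write $\conj_\gamma$ for its conjugacy class, $\ell(\gamma)$ for its translation length, and $\gamma_0$ for the primitive element of which it is a positive power.

\begin{introthm}\label{main}
Suppose that $M$ is closed or, more generally, that $\Lambda$ is thick. There is $\kappa=\kappa(M)>0$ such that for all $\id\neq\gamma\in\Gamma$, all $x,y\in\mt$ and all $T\ge\ell(\gamma)$,
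\[
\#\big(B_T(x)\cap\conj_\gamma\cdot y\big)=\sigma\, e^{\frac\delta2T}\Big(1+\bO_{x,y}\big(e^{-\kappa(T-\ell(\gamma))}\big)\Big).
\]
The implied constant does not depend on $\gamma$. The constant $\sigma=\sigma(x,y,\gamma)$ is given by \eqref{sigma}, and $\sigma\asymp_{x,y}\ell(\gamma_0)e^{-\delta\ell(\gamma)/2}$.
\end{introthm}

\medskip
{\bf Previous works.}
The problem goes back to Huber \cite{Hub} for hyperbolic surfaces. Parkkonen and Paulin \cite{PP15} treated constant curvature in higher dimensions and found the order of growth in variable curvature. The closest result to ours is due to Honaryar \cite{Hon}. He obtained an exponentially small error term, with a constant depending on $\gamma$, for closed $M$ with $n=2$ or $\fb\le\frac{n-1}{n-2}$. Recently Baumgartner and Pollicott \cite{BP} proved the asymptotic formula, without an error term, for convex cocompact actions on $\operatorname{CAT}(-1)$ spaces with mixing geodesic flow.

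Pinching enters \cite{Hon} twice. It gives exponential mixing of the Bowen--Margulis measure, through \cite{GLP}. It also gives the H\"older dependence of the mass of a strong stable ball on its radius, the RHC condition, which is a hypothesis of the error terms in \cite{PP17}. We avoid the RHC condition, and we prove the mixing we need.

\medskip
{\bf Adjusted counts.}
As in \cite{Hon}, Theorem \ref{main} is reduced to a count in which the distance is corrected at both ends. Let $\mb=\mt\cup\partial_\infty\mt$ and $d_o(p,q)=e^{-(p|q)_o}$, where $(p|q)_o$ is the Gromov product. A real function $F$ on a subset of $\mb$ is \emph{$(o,K)$--Lipschitz} if $|F|\le K$ and $|F(p)-F(q)|\le Kd_o(p,q)$. Let $(\mu_p)$ be the Patterson--Sullivan density, normalized as in Section \ref{background}.

\begin{introthm}\label{adjusted}
If $\Lambda$ is thick, there is $\kappa=\kappa(M)>0$ with the following property. Let $o,x$ be within distance $K$ of the convex hull of $\Lambda$. Let $A\ge0$ and $F$ be $(o,K)$--Lipschitz on $\mb$, and let $G$ be $(x,K)$--Lipschitz on $\mb$. Suppose that $h\colon\Gamma\to\RR$ satisfies
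\[
\big|h(g)-d(o,gx)-F(gx)-G(g^{-1}o)\big|\le Ke^{-d(o,gx)}\qquad\text{whenever }A(gx)\ne0.
\]
Then for $R\ge0$,
\[
\sum_{h(g)\le R}A(gx)=\frac{e^{\delta R}}{\delta}\Big(\int Ae^{-\delta F}d\mu_o\int e^{-\delta G}d\mu_x+\bO_K(e^{-\kappa R})\Big).
\]
\end{introthm}

The case $A=1$, $F=G=0$ gives an exponentially small error term in Margulis' orbit count for every closed negatively curved manifold. The dynamical input concerns the geodesic flow $\cG_t$ on its non-wandering set $\Omega\subset T^1M$.

\begin{introthm}\label{mixing}
Suppose that $\Lambda$ is thick, and let $\mathfrak m$ be the equilibrium state of a H\"older potential on $\Omega$. For every $\alpha>0$ there are $C,c>0$ such that for all $\alpha$--H\"older $f_1,f_2$ and all $t\ge0$,
\[
\Big|\int f_1\cdot f_2\circ\cG_t\,d\mathfrak m-\int f_1\,d\mathfrak m\int f_2\,d\mathfrak m\Big|\le Ce^{-ct}\|f_1\|_\alpha\|f_2\|_\alpha .
\]
\end{introthm}

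\medskip
{\bf Remarks.}
\begin{enumerate}[(i)]
\item For closed $M$, Theorem \ref{mixing} is contained in Stoyanov's preprint \cite{Sto25} on contact Anosov flows, which follows \cite{Dol,GLP,Sto23}. That preprint is not used here, and our proof does not involve Pesin sets. In infinite volume, the earlier results we know of require regularity of the invariant foliations \cite{Sto11} or a locally symmetric metric (see \cite{Kha}).
\item We use Dolgopyat's method of majorants \cite{Dol}. Adapting the scale to the point, and gaining only at a positive proportion of times, are ideas found in \cite{Sto23,TZ}. The new step is in Section \ref{regular}. There we show that the $C^k$ norm of the mixed Hessian of the distance function, divided by its size at a point, has negative drift along random geodesics. This combines the rescaling of jets familiar from Yomdin's work \cite{Yom} with the idea of a Margulis function \cite{EMM}.
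\item The exponent $\kappa$ is not explicit. We do not know whether thickness can be dropped in infinite volume. Without it, even mixing is tied to the problem of non-arithmeticity of the length spectrum \cite[\S8.1]{PPS}. Thickness is used only to prove Theorem \ref{mixing}, so Theorems \ref{main} and \ref{adjusted} hold whenever the Bowen--Margulis measure is exponentially mixing.
\end{enumerate}

\medskip
{\bf Notation and conventions.}
We write $A=\bO(B)$ if $|A|\le CB$, and $A\asymp B$ if each is $\bO$ of the other. Constants $C,c>0$ may change from line to line. They depend on $M$ and on the data fixed in the section at hand.

\section{Background}\label{background}

The Gromov product $(p|q)_o=\frac12(d(o,p)+d(o,q)-d(p,q))$ extends continuously to $\mb\times\mb$. The Busemann cocycle is $\beta_\xi(p,q)=\lim_{z\to\xi}(d(p,z)-d(q,z))$. For $o,z\in\mt$, $p,q\in\mb$ and $\xi\in\partial_\infty\mt$, the definitions give
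\begin{equation}\label{identities}
\begin{gathered}
(p|q)_z=(p|q)_o+d(o,z)-(p|z)_o-(q|z)_o,\\
(p|z)_o+(p|o)_z=d(o,z),\qquad \beta_\xi(z,o)=d(o,z)-2(\xi|z)_o .
\end{gathered}
\end{equation}
Since $\mt$ is $\operatorname{CAT}(-1)$, the function $d_o$ satisfies the triangle inequality on $\mb$ \cite[Theorem 5.1]{NS}. Hence
\begin{equation}\label{lip}
(p|q)_o\le C,\quad d_o(p,p')\le\tfrac12e^{-C}\quad\Longrightarrow\quad|(p|q)_o-(p'|q)_o|\le2e^Cd_o(p,p').
\end{equation}
If we reset $d_o$ to $0$ on the diagonal, it becomes a metric. So $(o,K)$--Lipschitz functions extend to $\mb$, by McShane's formula and truncation. Comparison with the hyperbolic plane gives, for $0\le\phi\le\pi/2$,
\begin{equation}\label{hinge}
\angle_p(u,v)=\pi-\phi\quad\Longrightarrow\quad0\le(u|v)_p\le-\log\cos(\phi/2)\le\phi^2 .
\end{equation}

We use the following standard facts \cite{Coo,Rob,PPS}. The measures $\mu_p$ are $\Gamma$--equivariant, have no atoms, have support $\Lambda$, and satisfy $d\mu_p/d\mu_q=e^{-\delta\beta_\xi(p,q)}$. Nonempty open subsets of $\Lambda$ have Hausdorff dimension $\delta$ for $d_o$, and $\#\{g:d(o,gx)\le R\}=\bO(e^{\delta R})$. Describe a unit vector by its backward and forward endpoints $\eta,\xi$ and a time parameter. These Hopf coordinates are locally H\"older, and in them
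\[
d\tBM=e^{2\delta(\eta|\xi)_o}\,d\mu_o(\eta)\,d\mu_o(\xi)\,dt .
\]
This measure does not depend on $o$, and it descends to a measure $\mBM$ on $\Omega$. We normalize $(\mu_p)$ so that $\mBM$ has mass one. It is then the equilibrium state of the zero potential.

\begin{lemma}\label{examples}
If $\delta>(n-2)\fb$, then $\Lambda$ is thick.
\end{lemma}
\begin{proof}
Geodesics issuing from $\eta$ diverge at exponential rate at most $\fb$. So on a compact part of a horosphere, $d_o$ is $\bO$ of the Riemannian distance raised to the power $1/\fb$. A $C^1$ hypersurface of the horosphere therefore has $d_o$--dimension at most $(n-2)\fb<\delta$.
\end{proof}

\section{Reduction to adjusted counts}

In this section we deduce Theorem \ref{main} from Theorem \ref{adjusted}. Constants may depend on $x,y$, but not on $\gamma$. Put $\ell=\ell(\gamma)$ and $\ell_0=\ell(\gamma_0)$. Let $L\colon\RR\to\mt$ be the axis of $\gamma$, running at unit speed from $\gamma^-$ to $\gamma^+$. For $o\in L$ set
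\[
u_o(p)=(p|\gamma^+)_o-(p|\gamma^-)_o .
\]
For $p\in\mt$ this equals $\frac12(\beta_{\gamma^-}(p,o)-\beta_{\gamma^+}(p,o))$. Hence $u_{L(s)}=u_{L(0)}-s$ and $u_o(\gamma_0p)=u_o(p)+\ell_0$.

Pointed geodesics with endpoints in $\Lambda$ form a compact set modulo $\Gamma$, and $\mu_o$ has no atoms. So there is $R_0$, independent of $\gamma$ and $o$, with $\mu_o\{|u_o|<R_0\}\ge c$. Put $S_o=\{p\in\mb:|u_o(p)|\le R_0+1\}$.

\begin{proposition}\label{reduction}
There is $K$, independent of $\gamma$ and of $o\in L$, such that
\[
F_o(p)=-(p|\gamma p)_o-(p|\gamma^{-1}o)_o
\]
is $(o,K)$--Lipschitz on $S_o$, and $G(p)=\frac12d(x,y)-(y|p)_x$ is $(x,K)$--Lipschitz on $\mb$. Moreover, whenever $gx\in S_o$,
\[
\tfrac12\big(d(gx,\gamma gy)-\ell\big)=d(o,gx)+F_o(gx)+G(g^{-1}o)+\bO(e^{-d(o,gx)}).
\]
\end{proposition}
\begin{proof}
The claim about $G$ follows from \eqref{lip} and $(y|p)_x\le d(x,y)$.

Since $1=d_o(\gamma^-,\gamma^+)\le d_o(\gamma^-,p)+d_o(p,\gamma^+)$, one of the two products $(p|\gamma^\pm)_o$ is at most $\log2$. So both are bounded on $S_o$. By \eqref{lip}, $u_o$ is uniformly Lipschitz on a neighbourhood of $S_o$ of fixed size. Now $u_o(\gamma p)-u_o(p)=\ell$ is at least the length of the shortest closed geodesic of $M$. Therefore $d_o(p,\gamma p)\ge c$ on $S_o$.

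The point $z=\gamma^{-1}o$ lies on $[o,\gamma^-)$, so $(p|z)_o\le(p|\gamma^-)_o$ is bounded near $S_o$. For $p,p'$ near $S_o$, \eqref{identities} gives
\[
d_o(\gamma p,\gamma p')=d_z(p,p')\le Cd_o(p,p').
\]
With \eqref{lip}, this proves the claim about $F_o$.

Finally, we have the identities
\begin{align*}
d(gx,\gamma gy)&=d(o,gx)+d(z,gy)-2(gx|\gamma gy)_o,\\
d(z,gy)&=d(o,gy)+\ell-2(gy|z)_o,\\
d(o,gy)&=d(o,gx)+2G(g^{-1}o).
\end{align*}
As $d_o(gx,gy)\le e^{d(x,y)-d(o,gx)}$, replacing $gy$ by $gx$ in the two Gromov products costs $\bO(e^{-d(o,gx)})$.
\end{proof}

Define a measure on $\Lambda\setminus\{\gamma^\pm\}$ by
\[
d\mu^\gamma(\xi)=\exp\Big(-\delta\lim_{p\to\xi}\big(\tfrac12d(p,\gamma p)-d(o,p)\big)\Big)\,d\mu_o(\xi).
\]
For $o\in L$ the limit is $F_o(\xi)+\ell/2$. The measure does not depend on $o$, so it is $\gamma_0$--invariant. Let $\|\mu^\gamma\|$ be the mass of a fundamental domain for $\gamma_0$. Since $G(\eta)=\frac12\beta_\eta(y,x)$ on $\Lambda$, we have $e^{-\delta G}d\mu_x=\sqrt{d\mu_xd\mu_y}$. Put
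\begin{equation}\label{sigma}
\sigma=\frac{\|\mu^\gamma\|}{\delta}\int_\Lambda\sqrt{d\mu_x\,d\mu_y}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a Lipschitz probability density $\chi$ that is supported in $[-R_0-1,R_0+1]$ and positive on $[-R_0,R_0]$. The functions $A_s=\chi\circ u_{L(s)}$ are $(L(s),K)$--Lipschitz for a uniform $K$, and
\[
\sum_{i\in\mathbb Z}\int_0^{\ell_0}A_s(\gamma_0^ip)\,ds=1\qquad(p\ne\gamma^\pm).
\]
The centralizer of $\gamma$ is $\langle\gamma_0\rangle$, the action of $\Gamma$ is free, and $d(x,g^{-1}\gamma gy)=d(gx,\gamma gy)$. So with $h(g)=\frac12(d(gx,\gamma gy)-\ell)$ and $R=\frac12(T-\ell)$,
\[
\#\big(B_T(x)\cap\conj_\gamma\cdot y\big)=\int_0^{\ell_0}\sum_{h(g)\le R}A_s(gx)\,ds .
\]
By Proposition \ref{reduction}, Theorem \ref{adjusted} applies to the inner sum with $o=L(s)$, uniformly in $s$ and $\gamma$. The same partition of unity gives
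\[
\int_0^{\ell_0}\!\!\int A_se^{-\delta F_{L(s)}}\,d\mu_{L(s)}\,ds=e^{\delta\ell/2}\|\mu^\gamma\|.
\]
The left side is $\asymp\ell_0$, by the choice of $R_0$. Thus the count is $\sigma e^{\delta T/2}+\bO(\ell_0e^{(\delta-\kappa)R})$, with $\sigma\asymp\ell_0e^{-\delta\ell/2}$. The theorem follows, with $\kappa/2$ in place of $\kappa$.
\end{proof}

\section{Adjusted counts}

We now deduce Theorem \ref{adjusted} from Theorem \ref{mixing}. The unfolding is Roblin's \cite{Rob}, and the time shift by the adjustment functions is taken from \cite{Hon}. We use Lipschitz kernels of mass one in place of normalized indicator functions of stable balls. This is why the RHC condition does not appear. The possibility of using plateau functions is mentioned in \cite[p.~81]{Rob}. In this section constants depend only on $M$ and $K$.

Choose a Lipschitz function $\vartheta\colon[0,1]\to[0,1]$ that vanishes near $0$ and equals $1$ outside a slightly larger neighbourhood of $0$. For $p$ within $K$ of the convex hull, $z\in\mb$ and $\zeta\in\Lambda$, put
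\[
k_p(z,\zeta)=\frac{\vartheta(d_p(z,\zeta))}{\int\vartheta(d_p(z,\cdot))\,d\mu_p}.
\]
If the neighbourhoods are small enough, the denominator is bounded below, by cocompactness and the absence of atoms. So $k_p$ is bounded and Lipschitz in both variables, $(z|\zeta)_p$ is bounded on its support, and $\int k_p(z,\cdot)\,d\mu_p=1$.

Let $0<\epsilon<1$, and let $\varphi$ be a probability density on $[-\epsilon,\epsilon]$ with Lipschitz constant $\bO(\epsilon^{-2})$. For a unit vector $v$ with endpoints $\eta,\xi\in\Lambda$ and base point $\pi v$, set
\begin{align*}
f_1(v)&=A(\xi)e^{-\delta F(\xi)}\,k_o(\xi,\eta)\,e^{-2\delta(\eta|\xi)_o}\,\varphi\big(\beta_\xi(o,\pi v)+F(\xi)\big),\\
f_2(v)&=e^{-\delta G(\eta)}\,k_x(\eta,\xi)\,e^{-2\delta(\eta|\xi)_x}\,\varphi\big(\beta_\eta(x,\pi v)+G(\eta)\big).
\end{align*}
These functions are supported within bounded distance of $o$ and $x$ respectively. Their H\"older norms, for a fixed exponent, are $\bO(\epsilon^{-2})$. The product of their integrals against $\tBM$ is
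\[
I=\int Ae^{-\delta F}d\mu_o\int e^{-\delta G}d\mu_x .
\]
When $A(gx)=0$ we may redefine $h(g)$, so we assume that the hypothesis on $h$ holds for all $g$.

\begin{lemma}\label{unfold}
Let $t$ be large and $T_g=\int f_1(v)f_2(g^{-1}\cG_tv)\,d\tBM(v)$. Then $T_g=0$ unless $d(o,gx)=t+\bO(1)$, and in that range
\[
T_g=e^{-\delta h(g)}\big(A(gx)\,(\varphi*\varphi)(h(g)-t)+\bO(\epsilon^{-2}e^{-t})\big).
\]
\end{lemma}
\begin{proof}
Put $D=d(o,gx)$. If the integrand is nonzero, then $v$ lies near $o$ and $\cG_tv$ lies near $gx$. So $D=t+\bO(1)$, and $(\eta,\xi)$ lies in
\[
U=\{d_o(\xi,gx)\le Ce^{-D},\ d_{gx}(\eta,o)\le Ce^{-D}\}.
\]
By \eqref{identities}, for large $C$ the set $U$ also contains the support of $k_o(gx,\eta)k_{gx}(o,\xi)$. On $U$, \eqref{identities} and \eqref{lip} give
\[
(\eta|\xi)_o=(\eta|gx)_o+\bO(e^{-D}),\qquad(\eta|\xi)_{gx}=(o|\xi)_{gx}+\bO(e^{-D}).
\]
Along a fixed geodesic, the sum
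\[
\beta_\xi(o,\pi v)+\beta_\eta(gx,\pi\cG_tv)=D-t+2(\eta|\xi)_o-2(\eta|gx)_o
\]
is constant and equals $D-t+\bO(e^{-D})$. So the time integral of the two factors $\varphi$ is $(\varphi*\varphi)(h(g)-t)+\bO(\epsilon^{-2}e^{-D})$.

The factor $e^{-2\delta(\eta|\xi)_o}$ cancels the density of $\tBM$. Also
\[
e^{-2\delta(\eta|\xi)_{gx}}d\mu_o(\xi)=e^{-\delta D+2\delta(o|\xi)_{gx}-2\delta(\eta|\xi)_{gx}}d\mu_{gx}(\xi)=e^{-\delta D+\bO(e^{-D})}d\mu_{gx}(\xi).
\]
In $A$, $F$, $G$ and in the first argument of each kernel, replace $\xi$ by $gx$ and $\eta$ by $o$. This costs $\bO(e^{-D})$. What remains is $\iint k_o(gx,\eta)k_{gx}(o,\xi)\,d\mu_o(\eta)\,d\mu_{gx}(\xi)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjusted}]
The sum $\sum_gT_g$ is the correlation at time $t$ of the $\Gamma$--periodizations of $f_1$ and $f_2$. Only $\bO(e^{\delta t})$ terms are nonzero. By Theorem \ref{mixing} and Lemma \ref{unfold}, there is $0<\kappa_1\le\min(1,\delta/2)$, depending only on $M$, such that
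\[
\sum_gA(gx)e^{-\delta h(g)}(\varphi*\varphi)(h(g)-t)=I+\bO(\epsilon^{-4}e^{-\kappa_1t}).
\]
We may assume that $R$ is large. Multiply by $e^{\delta t}$ and integrate over $[R/2,R]$. The right side becomes $Ie^{\delta R}/\delta+\bO(\epsilon^{-4}e^{(\delta-\kappa_1)R})$.

On the left, $A(gx)$ receives a weight in $[0,1+\bO(\epsilon)]$. The weight is $0$ if $h(g)>R+2\epsilon$, and it is $1+\bO(\epsilon)$ if $R/2+2\epsilon\le h(g)\le R-2\epsilon$. There are $\bO(e^{\delta R/2})$ elements with $h(g)\le R/2+2\epsilon$. Since $A\ge0$, applying this with $R\pm2\epsilon$ in place of $R$ gives
\[
\sum_{h(g)\le R}A(gx)=e^{\delta R}\big(I/\delta+\bO(\epsilon+\epsilon^{-4}e^{-\kappa_1R})\big).
\]
Take $\epsilon=e^{-\kappa_1R/5}$.
\end{proof}

\section{The symplectic form of a word}

The rest of the paper proves Theorem \ref{mixing}, and $\Lambda$ is assumed thick. From now on $x$ and $y$ denote sequences of symbols. All the geometry takes place within bounded distance of the convex hull, where the metric has bounded derivatives of every order.

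\medskip
{\bf The coding.}
The set $\Omega$ is a basic hyperbolic set, so it has proper Markov families of arbitrarily small size \cite{Bow}. Fix a small $r_0>0$ and a family of size much smaller than $r_0$. Replace the shift by a high power, restricted to a cyclic class. This gives a mixing subshift of finite type $(\Sigma,\sigma)$; the constant \eqref{sigma} will not reappear.

A sequence $\bx\in\Sigma$ determines, up to $\Gamma$, a geodesic $L_\bx$ and a chain of lifted rectangles through which it passes. In the $i$-th rectangle mark a vector $v_i$, with base point $o_i$, which modulo $\Gamma$ depends only on the symbol $x_i$. Let $D_i$ be the image under $\exp$ of the closed $r_0$--ball in $v_i^\perp$. We identify $D_i$ with a Euclidean ball, in a way that depends only on $x_i$. Up to $\Gamma$, the chain $D_t,\dots,D_j$ depends only on the word $x_t\cdots x_j$.

A \emph{past} $y=(y_i)_{i\le0}$ and a \emph{future} $x=(x_i)_{i\ge0}$ with $y_0=x_0$ combine into $yx\in\Sigma$. The coding has the following standard properties.
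\begin{enumerate}[(C1)]
\item With $D_0$ fixed, the endpoints $\eta$ and $\xi$ of $L_{yx}$ are H\"older functions of $y$ and of $x$ respectively. The set of $\xi$ coming from a cylinder of futures has nonempty interior in $\Lambda$. The same holds for pasts.
\item The distances $d(o_i,o_{i+1})$ are bounded, and are as large as we wish. For $t<j$, $p\in D_t$ and $q\in D_j$, the segment $[p,q]$ meets each $D_i$ with $t\le i\le j$ once, almost orthogonally. For $t<i<j$ it does so in the inner half of $D_i$. The same holds in the limits $p\to\eta$ and $q\to\xi$.
\item The function $r(x)=\beta_\xi(o_0,o_1)>0$ is H\"older and depends only on the future. The flow on $\Omega$ is a H\"older factor of the suspension of $\Sigma$ with roof $r$: send $(\bx,s)$ to the tangent vector $v$ of $L_\bx$ with $\beta_\xi(o_0,\pi v)=s$. The measure $\mathfrak m$ is the image of the suspension of a Gibbs measure $\nu$ with H\"older potential \cite{BR}.
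\end{enumerate}
Under $\nu$, the conditional law of the future given the past is equivalent to $\nu(\,\cdot\mid x_0)$, with density bounded above and below. The same holds with time reversed.

For a word $w=x_t\cdots x_j$ with $t<j$, define a $2$--form on $D_t\times D_j$ by
\[
\omega_w=\sum_{a,b}\frac{\partial^2d(p,q)}{\partial p_a\partial q_b}\,dp_a\wedge dq_b .
\]
Pointwise and $C^k$ norms are maxima of the absolute values of coefficients and their partial derivatives. Put $s(w)=\sup|\omega_w|$. For words of one symbol, let $s(w)$ be twice the maximum of $s$ over words of two symbols. If $\bx$ contains $w$ in positions $t,\dots,j$, put $z_w(\bx)=(L_\bx\cap D_t,L_\bx\cap D_j)$.

\begin{lemma}\label{geometry}
There are $\lambda>0$ and $\theta_0<1$ with the following properties.
\begin{enumerate}[(i)]
\item Let $W$ extend $w$, and let $\psi$ send a pair of points in the end discs of $W$ to the points where the segment joining them meets the end discs of $w$. Then $\psi^*\omega_w=\omega_W$. If $W$ has one more symbol than $w$, then
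\[
0<e^{-\lambda}|\omega_w(\psi z)|\le|\omega_W(z)|\le\tfrac12|\omega_w(\psi z)|.
\]
In particular $s(W)\le s(w)/2$.
\item For $t<i<j$, the map $(p,q)\mapsto[p,q]\cap D_i$ on $D_t\times D_j$ has derivatives of each order $k\geq1$ bounded by $C_k\theta_0^{\min(i-t,\,j-i)}$.
\item For $i<j$, the map $D_j\to D_i$ along the geodesics issuing from $\eta$ has derivatives of each order $k\ge1$ bounded by $C_k\theta_0^{j-i}$. For $j=i+1$, its differential has an inverse of norm at most $e^\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The $1$--form $d_qd(p,q)$ is the pullback of the Liouville form under the map that sends $(p,q)$ to the forward unit tangent of $[p,q]$ at $q$. The exterior derivative of the Liouville form is flow invariant and annihilates the flow direction, so it descends to the space of geodesics. Both $\omega_w$ and $\omega_W$ are pullbacks of this one form, which gives $\psi^*\omega_w=\omega_W$.

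By (C2), $|\omega_w(p,q)|$ is comparable to $\max|Z'(q)|/|Z(p)|$, taken over the nonzero normal Jacobi fields $Z$ along $[p,q]$ with $Z(q)=0$. The constants do not depend on the spacing of the discs. If $p$ moves away from $q$ by a distance $u$, Rauch's theorem shows that $|Z(p)|$ is multiplied by a factor between $e^u$ and $Ce^{\fb u}$. The spacing is large and bounded, so the inequality follows. Extension at the other end is symmetric.

(ii) Fix $p,q$ and use Fermi coordinates along $[p,q]$. Nearby geodesics are graphs of solutions of an equation $Y''=\Phi(u,Y,Y')$, and $\Phi$ has uniformly bounded derivatives of every order. A reparametrization of $u$ near the two ends turns the conditions of starting on $D_t$ and ending on $D_j$ into Dirichlet data. The linearization at $Y=0$ is the Jacobi operator $Y''+\mathsf RY$, with $\langle\mathsf RY,Y\rangle\le-|Y|^2$. The maximum principle for $|Y|^2$ bounds $\sup|Y|$ by the boundary values and $\sup|Y''+\mathsf RY|$. So the linearized Dirichlet problem has an inverse, from $C^0$ to $C^2$, that is bounded independently of the length of $[p,q]$.

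By the implicit function theorem, the map in (ii) has derivatives of every order bounded independently of $t,i,j$. Its image has diameter $\bO(e^{-c\min(i-t,j-i)})$, because segments with nearby endpoints converge exponentially. Interpolating the $C^k$ norm between the $C^0$ and $C^{2k}$ norms gives the claim with $\theta_0=e^{-c/2}$, for every $k$.

(iii) Let $t\to-\infty$ in (ii). The last assertion is again Rauch's theorem.
\end{proof}

It is essential that $\theta_0$ does not depend on $k$. Fix $l\ge2$ with $\theta_0^{\,l}\le e^{-2\lambda-1}$, and put
\[
k=2l+2,\qquad N(w)=\|\omega_w\|_{C^k}.
\]
For a form $\alpha$, let $|\alpha|_z$ be the largest absolute value at $z$ of a derivative of order less than $l$ of a coefficient of $\alpha$.

\begin{lemma}\label{jets}
There are $n_0\ge1$ and $c_0>0$ with the following property. Let $\psi$ be the map of Lemma \ref{geometry}(i) for an extension by $n_0$ symbols at each end, or the map of Lemma \ref{geometry}(iii) with $j=i+n_0$. Let $\alpha$ be a $1$--form or a $2$--form, let $k'\in\{l,k\}$, and let $z$ lie in the image of $\psi$. Then $\|\psi^*\alpha\|_{C^{k'}}\le C\|\alpha\|_{C^{k'}}$, and
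\[
|\alpha|_z\le c_0\|\alpha\|_{C^{k'}}\quad\Longrightarrow\quad\|\psi^*\alpha\|_{C^{k'}}\le\tfrac12e^{-2\lambda n_0}\|\alpha\|_{C^{k'}} .
\]
\end{lemma}
\begin{proof}
The derivatives of $\psi$ of orders $1,\dots,k+1$ are at most $b=C\theta_0^{n_0}$, and $b\le1$ for large $n_0$. A derivative of a coefficient of $\psi^*\alpha$ is a sum of terms, each the product of an $i$-th derivative of a coefficient of $\alpha$ with at least $i$ derivatives of $\psi$. For $i<l$, Taylor's formula at $z$ bounds the first factor on the image of $\psi$ by $C(|\alpha|_z+b^{l-i}\|\alpha\|_{C^{k'}})$. Hence
\[
\|\psi^*\alpha\|_{C^{k'}}\le C\big(|\alpha|_z+\theta_0^{\,ln_0}\|\alpha\|_{C^{k'}}\big),
\]
with $C$ independent of $n_0$. Choose $n_0$ large, and then $c_0$ small.
\end{proof}

For a past $y$, let $Q(y)\subset D_0$ be the set of points $L_{yx}\cap D_0$ as $x$ varies. For a future $x$, define $P(x)\subset D_0$ in the same way, letting $y$ vary. The next lemma is our only use of thickness.

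\begin{lemma}\label{thick}
If a $C^i$ function on $D_0$ vanishes on $Q(y)$, then so do all its derivatives of order at most $i$. The same holds for $P(x)$.
\end{lemma}
\begin{proof}
By (C1), every neighbourhood in $Q(y)$ of a point of $Q(y)$ contains the projection, along geodesics from $\eta$, of a nonempty open subset of $\Lambda$. So it lies in no $C^1$ hypersurface. Thus a $C^1$ function that vanishes on $Q(y)$ has zero differential there. Now use induction on $i$.
\end{proof}

Let $w=x_0\cdots x_j$, let $x,x'$ be futures in the cylinder $[w]$, and let $y,y'$ be pasts ending in $x_0$. Write $y^ix$ for the future $y_{-i}\cdots y_{-1}x_0x_1\cdots$. The \emph{temporal distance} is
\[
\Delta(y,y';x,x')=\sum_{i\ge1}\big(r(y^ix)-r(y^ix')-r(y'^ix)+r(y'^ix')\big).
\]
Let $\Delta(w)$ be the maximum of its absolute value over all such $x,x',y,y'$.

\begin{lemma}\label{phase}
\begin{enumerate}[(i)]
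\item For $x,x'\in[w]$ and an admissible symbol $a$, we have $|r(ax)-r(ax')|\le Cs(w)$. So the $i$-th term of $\Delta$ is $\bO(2^{-i}s(w))$.
\item Let $j\ge1$, and fix $y_*x_*\in\Sigma$ with $x_*\in[w]$. Put $p=L_{yx_*}\cap D_0$ and $q=L_{y_*x}\cap D_j$, and define $p',q'$ in the same way from $y',x'$. Then
\[
\Delta(y,y';x,x')=d(p,q)-d(p,q')-d(p',q)+d(p',q')+\bO(s(w)^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $w$ is long, so that $s(w)$ is small. The direction from $p\in D_0$ to $q\in D_j$ is almost normal to $D_0$. It is therefore a Lipschitz function of $d_pd(p,q)|_{TD_0}$, whose derivative in $q$ is $\omega_w$. Hence $D_j$ subtends an angle $\bO(s(w))$ at each point of $D_0$. Symmetrically, $D_0$ subtends an angle $\bO(s(w))$ at each point of $D_j$. Let $\xi,\xi',\eta,\eta'$ be the endpoints given by $x,x',y,y'$.

(i) Rays from a point of $D_0$ to $\xi$ and to $\xi'$ cross $D_j$. So the function $\beta_\xi(\cdot,o_0)-\beta_{\xi'}(\cdot,o_0)$ has gradient $\bO(s(w))$ on $D_0$, and is itself $\bO(s(w))$ there. For $z=[o_{-1},\xi)\cap D_0$, \eqref{hinge} gives
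\[
\beta_\xi(o_{-1},z)-\beta_{\xi'}(o_{-1},z)=2(o_{-1}|\xi')_z=\bO(s(w)^2).
\]
Adding the two estimates proves (i).

(ii) We have $\sum_{i\le m}r(y^ix)=d(o_{-m},o_0)-2(\xi|o_{-m})_{o_0}$. So $\Delta$ is the alternating sum of the four numbers $-2(\eta|\xi)_{o_0}$. Now
\[
-2(\eta|\xi)_{o_0}=\beta_\eta(p,o_0)+\beta_\xi(q,o_0)+d(p,q)-2(\eta|q)_p-2(\eta|\xi)_q .
\]
The two Busemann terms cancel in the alternating sum. At $p$, the direction opposite to $\eta$ points to $D_j$, as does the direction to $q$. At $q$, the direction opposite to $\xi$ points to $D_0$, as does the direction to $\eta$. By \eqref{hinge}, the last two terms are $\bO(s(w)^2)$.
\end{proof}

\begin{lemma}\label{uni}
For every $K$ there is $c>0$ such that $\Delta(w)\ge cs(w)$ for all sufficiently long words $w$ that satisfy $N(w)\le K|\omega_w(z_w(\bx))|$ for some $\bx$.
\end{lemma}
\begin{proof}
Otherwise there are words $w_i$, of lengths tending to infinity, and sequences $\bx_i$ that satisfy the hypothesis, with $\Delta(w_i)/N(w_i)\to0$. Pass to a subsequence along which the shifts of $\bx_i$ to the first position of $w_i$ converge, and so do the shifts to the last position. Let $x$ be the future of the first limit, and $y$ the past of the second. Then $z_{w_i}(\bx_i)$ converges to a point $(p_*,q_*)\in P(x)\times Q(y)$.

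Let $o,o'$ be the centres of the end discs of $w_i$. The functions
\[
H_i(p,q)=\big(d(p,q)-d(p,o')-d(o,q)+d(o,o')\big)/N(w_i)
\]
are bounded in $C^k$, because they are double integrals of $\omega_{w_i}/N(w_i)$. A subsequence converges in $C^2$ to a function $H$ with $|\partial_p\partial_qH(p_*,q_*)|\ge1/K$.

Since $s(w_i)^2/N(w_i)\le s(w_i)\to0$, Lemma \ref{phase}(ii) and continuity of the coding give
\[
H(p,q)-H(p,q_*)-H(p_*,q)+H(p_*,q_*)=0\qquad\text{on }P(x)\times Q(y).
\]
Lemma \ref{thick} in the variable $q$ gives $\partial_qH(p,q_*)=\partial_qH(p_*,q_*)$ for $p\in P(x)$. The same lemma in the variable $p$ gives $\partial_p\partial_qH(p_*,q_*)=0$, a contradiction.
\end{proof}

\section{Regular words}\label{regular}

The goal of this section is Proposition \ref{many}, which says that the hypothesis of Lemma \ref{uni} holds often, at any prescribed scale. We begin by showing that hypersurfaces are negligible.

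\begin{lemma}\label{null}
Fix a past $y$ and $f\in C^{l+1}(D_0)$, and put $q_j(x)=L_{yx}\cap D_j$. The set of futures $x$ with $f(q_0(x))=0$ and $df(q_0(x))\ne0$ is $\nu$--null.
\end{lemma}
\begin{proof}
Let $Z=\{x:f(q_0(x))=0\}$, and take $x\in Z$ with $df(q_0(x))\ne0$. Let $f_j$ be the pullback of $f$ to $D_j$ along the geodesics from $\eta$, and put $N_j=\|df_j\|_{C^l}$. By Lemma \ref{geometry}(iii), $N_j\ge|df_j(q_j)|\ge ce^{-\lambda j}$. If $|df_j|_{q_j}\le c_0N_j$ held for all large $j$, Lemma \ref{jets} would give $N_j=\bO(e^{-2\lambda j})$. So the set $\mathcal J$ of $j$ with $|df_j|_{q_j}>c_0N_j$ is infinite.

We claim that there is $L$ such that, for every $j\in\mathcal J$, some extension of $x_0\cdots x_j$ by $L$ symbols defines a cylinder disjoint from $Z$. If not, choose $j_i\in\mathcal J$ such that all extensions by $i$ symbols meet $Z$. The functions $f_{j_i}/N_{j_i}$ vanish at $q_{j_i}$, so they are bounded in $C^{l+1}$. Along a subsequence they converge in $C^l$, and $\sigma^{j_i}(yx)$ converges to some $y'x'$. The limit function vanishes on $Q(y')$, yet it has a nonzero derivative of order at most $l$ at a point of $Q(y')$. This contradicts Lemma \ref{thick}.

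By the claim and the Gibbs property, $\nu(Z\mid x_0\cdots x_j)$ does not tend to $1$. By the martingale convergence theorem, this happens only for a null set of $x\in Z$.
\end{proof}

Let $\cF_{\le j}$ and $\cF_{\ge t}$ be the $\sigma$--algebras generated by the corresponding coordinates of $\Sigma$.

\begin{lemma}\label{uniform}
Given $\epsilon,b'>0$, there are $b\in(0,b')$, $L$ and $n_1$ with the following property. Fix the symbols in positions $\le j$. Let $w=x_t\cdots x_j$ with $j-t\ge n_1$, and let $\|f\|_{C^{l+2}(D_t\times D_j)}\le1$. Then the continuations for which
\[
|f(z_w)|\le b\qquad\text{and}\qquad|\partial_qf(z_w)|\ge b'
\]
lie in a set that depends only on $x_{j+1},\dots,x_{j+L}$ and has conditional measure at most $\epsilon$. The same holds with time reversed and $\partial_p$ in place of $\partial_q$.
\end{lemma}
\begin{proof}
Take $j=0$, and consider counterexamples with $b\to0$, $L\to\infty$ and $t\to-\infty$. Let $B_i$ be the union of the cylinders of depth $L$ that meet the set in question, for the $i$-th counterexample. Along a subsequence the pasts converge to some $y$, and the functions converge in $C^{l+1}$ to some $f$. By Lemma \ref{geometry}(iii), the first component of $z_w$ varies by $\bO(\theta_0^{|t|})$ with the future. So we may assume that it converges uniformly to a constant $p_*$.

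Put $f_*=f(p_*,\cdot)$. Every limit of points of the sets $B_i$ lies in the compact set
\[
\{x:f_*(q_0(x))=0,\ |df_*(q_0(x))|\ge b'\},
\]
which is null by Lemma \ref{null}. Hence $\nu(B_i)\to0$. The conditional measures are bounded by a fixed multiple of $\nu$, so we have a contradiction.
\end{proof}

For $\bx\in\Sigma$, $t<j$ and $w=x_t\cdots x_j$, put
\[
a(t,j)=|\omega_w(z_w(\bx))|,\qquad R(t,j)=N(w)/a(t,j).
\]
By Lemmas \ref{geometry}(i) and \ref{jets}, there is $C_1\geq2$ such that
\begin{equation}\label{growth}
R(t-n_0,j+n_0)\le C_1R(t,j).
\end{equation}

\begin{lemma}\label{drift}
For every $\epsilon>0$ there are $K_0$, $L$ and events $E^\pm(t,j)$ such that:
\begin{enumerate}[(i)]
\item $E^+(t,j)\in\cF_{\le j+L}$ and $\nu(E^+(t,j)\mid\cF_{\le j})\le\epsilon$;
\item $E^-(t,j)\in\cF_{\ge t-L}$ and $\nu(E^-(t,j)\mid\cF_{\ge t})\le\epsilon$;
\item if $R(t,j)>K_0$ and neither event occurs, then $R(t-n_0,j+n_0)\le\frac12R(t,j)$;
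\item $R(t,j)\le K_0$ if $j-t\le2n_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b_{l-1}=c_0$. For $i=l-2,\dots,0$ in turn, let $b_i$ be the number $b$ given by Lemma \ref{uniform} for $b'=b_{i+1}$ and a small fixed fraction of $\epsilon$. We may use the same $L$ and $n_1$ for all $i$.

For $j-t\ge n_1$, apply that lemma, with thresholds $b_i$ and $b_{i+1}$, to each $i$-th derivative of each coefficient of $\omega_w/N(w)$, for $0\le i\le l-2$. These functions have $C^{l+2}$ norm at most $1$, and there are boundedly many of them. Let $E^+$ be the union of the resulting sets. Let $E^-$ be the corresponding union with time reversed. For $j-t<n_1$ let both events be empty. This gives (i) and (ii).

Choose $K_0\ge1/b_0$ so large that $R\le K_0$ whenever $j-t\le\max(n_1,2n_0)$. This gives (iv). Suppose that $R(t,j)>K_0$, and let $e_i$ be the largest absolute value at $z_w$ of a derivative of order at most $i$ of a coefficient of $\omega_w/N(w)$. Then $e_0\le b_0$.

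If $e_{l-1}>c_0$, there is $i$ with $e_i\le b_i$ and $e_{i+1}>b_{i+1}$. So some derivative $f$ of order $i$ has $|f(z_w)|\le b_i$, while $|\partial_qf(z_w)|$ or $|\partial_pf(z_w)|$ exceeds $b_{i+1}$. Thus $E^+$ or $E^-$ occurs.

If $e_{l-1}\le c_0$, Lemma \ref{jets} shows that the extension multiplies $N$ by at most $\frac12e^{-2\lambda n_0}$. By Lemma \ref{geometry}(i), it multiplies $a$ by at least $e^{-2\lambda n_0}$. This proves (iii).
\end{proof}

\begin{lemma}\label{cover}
Let $(\cF_i)$ be a filtration, and let $A(i,B)\in\cF_{i+B}$ be events whose conditional probabilities given $\cF_i$ are at most $C_*e^{-c_*B}$. For every $b>0$ there are $B_0$ and $c>0$, depending only on $C_*,c_*,b$, with the following property. With probability at least $1-e^{-cm}$, the intervals $[i,i+B]\subset[0,2m]$ for which $B\ge B_0$ and $A(i,B)$ occurs cover at most $bm$ integers.
\end{lemma}
\begin{proof}
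If they cover more, Vitali's lemma gives a disjoint subfamily with $\sum B\ge bm/6$. A given disjoint family occurs with probability at most $\prod C_*e^{-c_*B}$. The sum over all such families is at most
\[
e^{-c_*bm/12}\Big(1+\sum_{B\ge B_0}C_*e^{-c_*B/2}\Big)^{2m+1}.
\]
Take $B_0$ large.
\end{proof}

\begin{proposition}\label{many}
For every $b_*>0$ there are $c_1,c_2,c,C>0$ with the following property. Call a word $w$ \emph{$\tau$--regular} if
\[
c_1\le\tau s(w)\le b_*\qquad\text{and}\qquad\Delta(w)\ge c_2s(w).
\]
Let $\tau$ be large and $m\ge C\log\tau$. Outside a set of $\nu$--measure $2e^{-cm}$, at least $m/4$ integers $j\in[m/2,m]$ are the right end of a $\tau$--regular word $x_t\cdots x_j$ with $t\ge m/4$.
\end{proposition}
\begin{proof}
Define $\varsigma>0$ by $3\varsigma=\log2/\log(2C_1)$, and apply Lemma \ref{drift} with $\epsilon^\varsigma=1/4$. Let $K>K_0$ be a large constant, chosen last, and put $\tau'=K\tau/b_*$.

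For each $j$, let $t(j)$ be the largest $t<j$ with $\tau'a(t,j)\le1$. By Lemma \ref{geometry}(i), for large $\tau$ we have
\[
e^{-\lambda}<\tau'a(t(j),j)\le1,\qquad j-t(j)\asymp\log\tau',
\]
and the map $j\mapsto t(j)$ is boundedly-to-one, with a bound depending only on $\lambda$. We take $C$ so large that $j-t(j)\le m/8$ and $L\le m/8$.

If $R(t(j),j)\le K$, then $x_{t(j)}\cdots x_j$ is $\tau$--regular, with $c_1=e^{-\lambda}b_*/K$ and with $c_2$ given by Lemma \ref{uni}. So it suffices to show that, with the stated probability, $R(t(j),j)>K$ for at most $m/4$ values of $j\in[m/2,m]$.

Take such a $j$ and put $t=t(j)$. Let $B\ge1$ be the least integer for which the pair $(t',j')=(t+Bn_0,\,j-Bn_0)$ has $R(t',j')\le K_0$. It exists by Lemma \ref{drift}(iv). By \eqref{growth}, $C_1^B\ge K/K_0$, so $B$ is large when $K$ is. Let $e$ be the number of $i\in[1,B-1]$ for which $E^+$ or $E^-$ occurs at $(t'-in_0,\,j'+in_0)$. By \eqref{growth} and Lemma \ref{drift}(iii),
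\[
K_0<R(t,j)\le K_0\,C_1^{e+1}\,2^{-(B-1-e)} .
\]
Hence $e+1>3\varsigma B$. So, for one of the two signs, at least $\varsigma B$ of these events occur. Moreover $a\le s\le N$ gives
\begin{equation}\label{scale}
e^{-\lambda}\le\tau's(x_{t'}\cdots x_{j'})\le K_0e^{2\lambda n_0B}.
\end{equation}

Let $A^+(j',B)$ be the event that, for some $t'$ satisfying \eqref{scale}, at least $\varsigma B$ of the events $E^+(t'-in_0,j'+in_0)$ with $1\le i<B$ occur. It belongs to $\cF_{\le j'+n_0B+L}$. We bound its probability given $\cF_{\le j'}$.

The set of $t'$ satisfying \eqref{scale} is $\cF_{\le j'}$--measurable. It has $\bO(B)$ elements, because $s$ at least halves with each added symbol. Fix one such $t'$. Some residue class of $i$ modulo $L$ contains at least $\varsigma B/L$ of the occurrences. Within a class, each event is measurable for the $\sigma$--algebra on which the next one is conditioned in Lemma \ref{drift}(i). Therefore
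\[
\nu\big(A^+(j',B)\mid\cF_{\le j'}\big)\le CB\cdot L\,2^{B/L+1}\epsilon^{\varsigma B/L}\le C'B\,2^{-B/L}.
\]
Here $C'$ and $L$ do not depend on $K$ or $\tau$. Exchanging the roles of $t'$ and $j'$, we define $A^-(t',B)$ and bound it in the same way given $\cF_{\ge t'}$.

We have shown that if $R(t(j),j)>K$, then one of two things happens. Either $j$ lies in an interval $[j',j'+n_0B+L]$ for which $A^+(j',B)$ occurs, or $t(j)$ lies in an interval $[t'-n_0B-L,t']$ for which $A^-(t',B)$ occurs. These intervals lie in $[0,2m]$, and $B\ge\log(K/K_0)/\log C_1$. Apply Lemma \ref{cover} in both time directions, with $b$ small. Then choose $K$ so large that all these intervals have length at least $B_0$. Since $j\mapsto t(j)$ is boundedly-to-one, the proposition follows.
\end{proof}

\section{The exponential decay of correlations}

We now work with functions of the future. The Gibbs measure $\nu$ has a normalized transfer operator $\cL f(x)=\sum_aJ(ax)f(ax)$, with $J>0$ H\"older, $\cL1=1$ and $\cL^*\nu=\nu$ \cite{PaPo}. Put $\cL_\zeta f=\cL(e^{-\zeta r}f)$.

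Let $|f|_\theta$ be the least constant with $|f(x)-f(x')|\le|f|_\theta\,\theta^{|w|}$, where $w$ is the longest common prefix of $x$ and $x'$. Put $\|f\|_\theta=\|f\|_\infty+|f|_\theta$. Fix any $\theta\in(\frac12,1)$ for which $|J|_\theta$ and $|r|_\theta$ are finite.

\begin{proposition}\label{ltwo}
There are $C,c>0$ such that $\int|\cL_{i\tau}^mf|^2d\nu\le Ce^{-cm}\|f\|_\theta^2$ for all large $\tau$ and all $m\ge C\log\tau$.
\end{proposition}

\begin{proof}
\emph{Step 1: the majorants.} For $x\ne x'$ with longest common prefix $w\neq\emptyset$, put
\[
\rho=\rho(x,x')=\tau s(w)+\theta^{|w|}.
\]
Then $\rho(ax,ax')\le\theta\rho$. By Lemma \ref{phase}(i), there is $C_0\ge1$, independent of $\tau$, such that
\[
|J(ax')e^{-i\tau r(ax')}-J(ax)e^{-i\tau r(ax)}|\le C_0\rho J(ax),\qquad|J(ax')-J(ax)|\le C_0\rho J(ax).
\]
Put $\epsilon=(1-\theta)/2$ and $A=2C_0/\epsilon$, so that $A'=A\theta+2C_0$ equals $(1-\epsilon)A$. Fix $\rho_0\le1/(3A)$ so small that, when $\tau s(w)\le\rho_0$, all partial sums of $\tau\Delta$ have absolute value at most $1$.

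Assume $f\ne0$. Put $f_t=\cL_{i\tau}^tf$, and define
\[
V_0=\|f\|_\theta^2,\qquad V_{t+1}=(1-\epsilon)\cL V_t+\epsilon|f_{t+1}|^2 .
\]
We claim that $|f_t|^2\le V_t$, and that whenever $\rho\le\rho_0$,
\begin{equation}\label{cone}
|f_t(x)-f_t(x')|\le A\rho\,V_t(x)^{1/2},\qquad|V_t(x)-V_t(x')|\le3A\rho\,V_t(x).
\end{equation}
This is clear for $t=0$. Assume it for $t$. Then $|f_{t+1}|^2\le\cL V_t$ by Cauchy--Schwarz, so $|f_{t+1}|^2\le V_{t+1}$. Using $V_t(ax')\le2V_t(ax)$ and Cauchy--Schwarz again, we get
\begin{align*}
|f_{t+1}(x)-f_{t+1}(x')|&\le A'\rho\,(\cL V_t(x))^{1/2},\\
|\cL V_t(x)-\cL V_t(x')|&\le3A'\rho\,\cL V_t(x),\\
\big||f_{t+1}(x)|^2-|f_{t+1}(x')|^2\big|&\le3A'\rho\,\cL V_t(x).
\end{align*}
Since $V_{t+1}\ge(1-\epsilon)\cL V_t$, this gives \eqref{cone} for $t+1$.

Put $\chi_t=1-|f_t|^2/\cL V_{t-1}\in[0,1]$. The last two inequalities show that $|\chi_t(x)-\chi_t(x')|\le6A\rho$ when $\rho\le\rho_0$. Also $V_t=(1-\epsilon\chi_t)\cL V_{t-1}$. Therefore
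\begin{equation}\label{product}
\int|f_m|^2d\nu\le\int V_m\,d\nu=\|f\|_\theta^2\int\prod_{t=1}^m\big(1-\epsilon\chi_t(\sigma^tx)\big)\,d\nu(x).
\end{equation}

\emph{Step 2: cancellation on a regular word.} Apply Proposition \ref{many} with $b_*=\rho_0/2$. We claim that there are $N,L',c_3>0$, independent of $\tau$, with the following property: if $t\ge N$ and $w$ is $\tau$--regular, then $\chi_t\ge c_3$ on a cylinder that extends $w$ by $L'$ symbols.

Choose $x,x'\in[w]$ and $y,y'$ that realize $\Delta(w)$. The length of $w$ tends to infinity with $\tau$, so we may assume $\theta^{|w|}\le c_1$. Then $\rho(x,x')\le2\tau s(w)\le\rho_0$. Let $u=y_{-N}\cdots y_{-1}$ and $u'=y'_{-N}\cdots y'_{-1}$. Write $r_N$ for the Birkhoff sum of $r$, and put
\[
\Theta=\tau\big(r_N(ux)-r_N(ux')-r_N(u'x)+r_N(u'x')\big).
\]
By Lemma \ref{phase}(i), we can fix $N$ so large that $\frac12c_2\tau s(w)\le|\Theta|\le1$ and $A\theta^N\le c_2/100$.

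Put $P_i=\cL^iV_{t-i}$. For $1\le i<N$ we have $P_i=(1-\epsilon)P_{i+1}+\epsilon\cL^i|f_{t-i}|^2$ and $|f_t|^2\le\cL^i|f_{t-i}|^2\le P_{i+1}$. Hence $P_i\le P_{i+1}$ and $P_i-|f_t|^2\ge(1-\epsilon)(P_{i+1}-|f_t|^2)$. It follows that
\begin{equation}\label{defect}
\chi_t\ge(1-\epsilon)^{N-1}\big(1-|f_t|^2/P_N\big).
\end{equation}

Suppose that $1-|f_t|^2/P_N\le b^2$ at both $x$ and $x'$, where $b$ is small. By Step 1, $\cL$ preserves the second inequality of \eqref{cone}. So after scaling we may assume $P_N(x)=1$ and $\frac12\le P_N(x')\le2$. Then $|f_t(x')|\ge\frac12$. Write $\phi=f_{t-N}$ and $V=V_{t-N}$, and let $J_N$ be the weight of $\cL^N$. We have the identity
\[
P_N(x)-|f_t(x)|^2=\sum_{|v|=N}J_N(vx)\Big(\big|e^{-i\tau r_N(vx)}\phi(vx)-f_t(x)\big|^2+V(vx)-|\phi(vx)|^2\Big),
\]
and the same identity at $x'$. All terms are nonnegative, and $J_N$ is bounded below. So for each $v$,
\[
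|\phi(vx)-e^{i\tau r_N(vx)}f_t(x)|\le C_Nb,\qquad|\phi(vx')-e^{i\tau r_N(vx')}f_t(x')|\le C_Nb,
\]
and $V(vx)\le4$ if $b$ is small. By \eqref{cone}, $|\phi(vx)-\phi(vx')|\le2A\theta^N\rho$. Hence
\[
\big|f_t(x)-e^{i\tau(r_N(vx')-r_N(vx))}f_t(x')\big|\le2A\theta^N\rho+2C_Nb .
\]
Comparing $v=u$ with $v=u'$ gives
\[
\tfrac18c_2\tau s(w)\le|e^{i\Theta}-1|\,|f_t(x')|\le\tfrac{8}{100}c_2\tau s(w)+4C_Nb .
\]
Since $\tau s(w)\ge c_1$, this is false for a suitable fixed $b>0$.

By \eqref{defect}, $\chi_t\ge2c_3:=(1-\epsilon)^{N-1}b^2$ at $x$ or at $x'$. On the cylinder of length $|w|+L'$ containing that point, $\rho\le\theta^{L'}\rho_0$. So $\chi_t\ge c_3$ on this cylinder if $L'$ is large. This proves the claim.

\emph{Step 3: many cancellations.} We may assume $m/4\ge N$. For $j\in[m/2,m]$, let $G_j\in\cF_{\le j}$ be the event that $x_t\cdots x_j$ is $\tau$--regular for some $t\ge m/4$. On $G_j$, take the largest such $t$. Let $S_j\subset G_j$ be the event that the next $L'$ symbols form the extension given by Step 2 for this $t$ and this word. Then $S_j\in\cF_{\le j+L'}$, and $\nu(S_j\mid\cF_{\le j})\ge c$ on $G_j$.

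A given $t$ serves for boundedly many $j$, because $c_1\le\tau s\le b_*$ and $s$ at least halves with each added symbol. So the product in \eqref{product} is at most $\exp(-c\sum_j\mathbf 1_{S_j})$.

Choose $\lambda'>0$ so small that $\exp(\lambda'\mathbf 1_{G_j}-\mathbf 1_{S_j})$ has conditional expectation at most $1$ given $\cF_{\le j}$. Multiply these along each residue class modulo $L'$, and apply H\"older's inequality to the $L'$ classes. We get
\[
\int\exp\Big(\frac1{L'}\sum_j(\lambda'\mathbf 1_{G_j}-\mathbf 1_{S_j})\Big)d\nu\le1 .
\]
By Proposition \ref{many}, $\sum_j\mathbf 1_{G_j}\ge m/4$ outside a set of exponentially small measure. By Markov's inequality, $\sum_j\mathbf 1_{S_j}\ge\lambda'm/8$ outside another such set. Substituting in \eqref{product} completes the proof.
\end{proof}

To conclude we use Dolgopyat's reduction of mixing to spectral bounds. Put $\|f\|_{\theta,\tau}=\|f\|_\infty+|f|_\theta/|\tau|$.

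\begin{theorem}[{\cite[Section 4]{Dol}}; see also \cite{Sto11}]\label{criterion}
Suppose that the suspension of $(\Sigma,\nu)$ with roof $r$ is weakly mixing. Suppose also that for every $\theta$ close to $1$ and every $\epsilon>0$ there are $C,c,a_0,\tau_0>0$ with
\[
\|\cL^m_{a+i\tau}f\|_{\theta,\tau}\le C|\tau|^\epsilon e^{-cm}\|f\|_{\theta,\tau}\qquad(|a|\le a_0,\ |\tau|\ge\tau_0,\ m\ge0).
\]
Then the suspension flow is exponentially mixing for H\"older functions.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mixing}]
We use two standard bounds \cite[Chapters 2 and 4]{PaPo}. The first is the spectral gap of $\cL$, which gives $\|\cL^mf\|_\infty\le\int|f|\,d\nu+Ce^{-cm}\|f\|_\theta$. The second is the Lasota--Yorke inequality: for $|a|\le1\le|\tau|$,
\begin{equation}\label{ly}
\|\cL^m_{a+i\tau}f\|_\infty\le e^{C|a|m}\|f\|_\infty,\qquad|\cL^m_{a+i\tau}f|_\theta\le Ce^{C|a|m}\big(|\tau|\|f\|_\infty+\theta^m|f|_\theta\big).
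\end{equation}
Let $\tau$ be large and $m\ge C\log\tau$. Since $|\cL_{i\tau}^{2m}f|\le\cL^m|\cL_{i\tau}^mf|$, Proposition \ref{ltwo} and these bounds give $\|\cL_{i\tau}^{2m}f\|_\infty\le C\tau e^{-cm}\|f\|_\theta$. One more use of \eqref{ly} gives $\|\cL_{i\tau}^{3m}f\|_\theta\le C\tau^2e^{-cm}\|f\|_\theta$. Small $m$ are covered by \eqref{ly}, and negative $\tau$ by complex conjugation. So for all large $|\tau|$ and all $m$,
\begin{equation}\label{axis}
\|\cL^m_{i\tau}\|_\theta\le C|\tau|^Ce^{-cm}.
\end{equation}

The function $\zeta\mapsto\log\|\cL^m_\zeta\|_\theta$ is subharmonic. Consider the two half-discs of radius $1$ centred at $i\tau$, with diameter on the imaginary axis. Seen from $a+i\tau$, the diameter has harmonic measure $1-\bO(|a|)$. Use \eqref{axis} on the diameter and \eqref{ly} on the arc. This extends \eqref{axis} to $\cL_{a+i\tau}^m$ for small $|a|$, with a smaller $c$. A weighted geometric mean with the bound $\|\cL^m_{a+i\tau}\|_{\theta,\tau}\le Ce^{C|a|m}$ from \eqref{ly} then gives the estimate required in Theorem \ref{criterion}.

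Finally, if the flow were not weakly mixing, then $e^{i\tau r}$ would be a H\"older coboundary for some $\tau\ne0$ \cite[Chapter 6]{PaPo}. The same would hold for all multiples of $\tau$, contradicting \eqref{axis}. So Theorem \ref{criterion} applies. By (C3), this proves Theorem \ref{mixing}, and with it Theorems \ref{adjusted} and \ref{main}.
\end{proof}

\begin{thebibliography}{EMM98}
\bibitem[BP26]{BP} A. Baumgartner and M. Pollicott, \emph{Orbital counting in conjugacy classes}, arXiv:2605.06381.
\bibitem[Bow73]{Bow} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).
\bibitem[BR75]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[Coo93]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[Dol98]{Dol} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
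\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem[GLP13]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).
\bibitem[Hon22]{Hon} P. Honaryar, \emph{The growth of a fixed conjugacy class in negative curvature}, arXiv:2208.05165.
\bibitem[Hub56]{Hub} H. Huber, \emph{\"Uber eine neue Klasse automorpher Funktionen und ein Gitterpunktproblem in der hyperbolischen Ebene I}, Comment. Math. Helv. 30 (1956).
\bibitem[Kha23]{Kha} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.
\bibitem[N\v S16]{NS} B. Nica and J. \v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).
\bibitem[PP15]{PP15} J. Parkkonen and F. Paulin, \emph{On the hyperbolic orbital counting problem in conjugacy classes}, Math. Z. 279 (2015).
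\bibitem[PP17]{PP17} J. Parkkonen and F. Paulin, \emph{Counting common perpendicular arcs in negative curvature}, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem[PaP90]{PaPo} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem[PPS15]{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).
\bibitem[Rob03]{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).
\bibitem[Sto11]{Sto11} L. Stoyanov, \emph{Spectra of Ruelle transfer operators for Axiom A flows}, Nonlinearity 24 (2011).
\bibitem[Sto23]{Sto23} L. Stoyanov, \emph{Spectral properties of Ruelle transfer operators for regular Gibbs measures and decay of correlations for contact Anosov flows}, Mem. Amer. Math. Soc. 283 (2023).
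\bibitem[Sto25]{Sto25} L. Stoyanov, \emph{Gibbs measures for contact Anosov flows are all exponentially mixing}, arXiv:2501.02537.
\bibitem[TZ23]{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem[Yom87]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).
\end{thebibliography}

\end{document}
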